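\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Shape optimisation with pointwise cost functions:\\
from adjoint states to the sharp Chang--Marshall inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study shape functions that evaluate a least harmonic majorant at a single point. For a planar domain $\Omega$ of finite area we show that the least harmonic majorant of $\exp(\pi|x-y|^2/|\Omega|)$ is at most $e$ at the point $y$, and we find all cases of equality. Hence the best constant in the Chang--Marshall inequality is $e$, as conjectured by Andreev and Matheson. This remains true when the Dirichlet integral is replaced by the area of the image. The same method proves Sakai's conjecture on harmonic majorants of $|x|^p$ in every dimension $d\ge2$. The proofs differentiate the cost function by means of an adjoint state with a Dirac source, and use the level sets of the adjoint state to deform the domain.
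\end{abstract}

\noindent\textbf{\textit{Keywords: }} shape optimisation, adjoint state, Chang--Marshall inequality, harmonic majorants, weighted isoperimetric inequalities

\noindent\textbf{\textit{AMS classification: }} 49Q10, 30C70, 30H10, 31A05, 31B05

\section*{Introduction}

The cost function of a shape optimisation problem may be the value of the state at one point, or the maximum of such values. Some classical extremal problems of function theory are of this kind. Let $f(z)=\sum_{n\ge1}a_nz^n$ be holomorphic in the unit disc $\D$ with $\sum n|a_n|^2\le1$, that is, with Dirichlet integral at most $\pi$. Answering a question of Moser, Chang and Marshall \cite{CM} proved that
\begin{equation}\label{eq:CM}
\frac1{2\pi}\int_0^{2\pi}e^{|f(e^{i\theta})|^2}\,d\theta\le C
\end{equation}
with a universal constant $C$; see \cite{Ma} for a second proof. Andreev and Matheson \cite{AM} conjectured that $f(z)=z$ is extremal, so that the best constant is $C=e$. They showed that this function is a local maximum in a certain sense. Further properties of the functional and of its possible maximisers were obtained in \cite{CiM,MP}. Ess\'en \cite{Es} strengthened \eqref{eq:CM}, again with an unspecified constant, by assuming only that the set $f(\D)$ has area at most $\pi$. In his form the inequality bounds the least harmonic majorant of $e^{|x|^2}$ at one point, uniformly over all domains of given area.
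\\[0.3cm]
The analogous problem for powers makes sense in any dimension. Let $h_p$ be the least harmonic majorant of $|x|^p$ in a domain $\Omega\subset\R^d$ that contains $0$ and has the volume of a ball of radius $r$. One asks for which $p$
\begin{equation}\label{eq:Sakai}
h_p(0)\le r^p .
\end{equation}
For $d=p=2$ this goes back to Alexander, Taylor and Ullman \cite{ATU}. Sakai \cite{Sa} proved \eqref{eq:Sakai} for $p\le d+2^{1-d}$, and his conjecture is that the exact range is $p\le d+2$. To the best of our knowledge both conjectures have remained open.
\\[0.3cm]
In this work we prove both. We show that \eqref{eq:CM} holds with $C=e$, even under Ess\'en's weaker hypothesis, and that \eqref{eq:Sakai} holds for all domains exactly when $p\le d+2$. In each case we determine the extremal domains.
\\[0.3cm]
Our formulation follows Sturm's treatment of maximum-type shape functions \cite{St}. There the maximum is resolved into pointwise cost functions, and each of these is given an adjoint state with a Dirac source. The Lagrangian is evaluated at the adjoint state of the \emph{perturbed} domain, so the state itself never has to be differentiated. Our computation is similar, and uses a deformation for which the perturbed adjoint state is known exactly: the domain is shrunk to a point through the superlevel sets of $|x|^{d-2}G$, where $G$ is the adjoint state. The derivative of the cost function can then be followed along the whole deformation.
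\\[0.3cm]
To find the sign of this derivative we combine the Cauchy--Schwarz inequality on level sets, in the manner of \cite{Ta}, with two weighted isoperimetric inequalities. The first is reduced to Carleman's inequality \cite{Ca,BR} by replacing a boundary curve $z$ with the curve $\exp\int\bar z\,dz$. This substitution is the central new step. The second adapts Gromov's transport proof of the isoperimetric inequality, in the version with the Brenier map; cf. \cite{FMP}.

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the known results that we use.

In Section~\ref{sec:shape} we state the main theorems, analyse the adjoint state and compute the derivative of the cost function.

Section~\ref{sec:iso} contains the two weighted isoperimetric inequalities.

In Section~\ref{sec:max} we prove the main theorems and show that discs are the only local maximisers of the exponential cost function.

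In Section~\ref{sec:holo} we return to holomorphic functions, give a second, direct proof of \eqref{eq:CM} with $C=e$, and show by examples that the exponents cannot be raised.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\ge2$, $B_r\subset\R^d$ is the open ball of radius $r$ centred at $0$, and $\omega_d:=|B_1|$. A domain is a connected open set. We call it \emph{smooth} if it is bounded and has a $C^\infty$ boundary. Its \emph{volume radius} is $r(\Omega):=(|\Omega|/\omega_d)^{1/d}$. We identify $\R^2$ with $\C$.

\subsection{Harmonic majorants and Green functions}
The facts in this subsection can be found in \cite{AG}. Let $\Omega$ be a domain of finite measure with $0\in\Omega$, and let $\Omega^1\Subset\Omega^2\Subset\cdots$ be smooth domains that contain $0$ and exhaust $\Omega$.

Let $\psi$ be continuous and subharmonic on $\R^d$. The harmonic functions in $\Omega^k$ with boundary values $\psi$ increase with $k$. Their limit is the \emph{least harmonic majorant} of $\psi$ in $\Omega$, which may a priori be identically $+\infty$.

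The fundamental solution of $-\Delta$ is
\[
E(x):=-\frac1{2\pi}\log|x|\quad(d=2),\qquad E(x):=\frac{|x|^{2-d}}{d(d-2)\omega_d}\quad(d\ge3).
\]
The Green functions of $\Omega^k$ with pole $0$ increase to the Green function $G$ of $\Omega$. We have $G=E-R$, where $R$ is harmonic in $\Omega$, and $R>0$ if $d\ge3$. The function $G$ tends to zero at all boundary points outside a polar set. A relatively closed polar subset of a domain has measure zero, does not disconnect the domain, and is removable for bounded harmonic functions.

\subsection{Carleman's inequality}
\begin{theorem}[\cite{Ca,BR}]\label{thm:carleman}
Let $P\subset\C$ be the interior of a simple closed polygon. Let $\lambda\ge0$ be continuous on $\C$ with $\log\lambda$ subharmonic. Then
\[
4\pi\int_P\lambda^2\,dx\le\Big(\int_{\partial P}\lambda\,ds\Big)^2 .
\]
\end{theorem}

We need a version for curves with self-intersections.

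\begin{lemma}\label{lem:curve}
Let $\beta\ge1$ and let $\zeta$ be a closed $C^1$ curve in $\C\setminus\{0\}$. Then
\begin{equation}\label{eq:curve}
4\pi\oint\frac\beta2|\zeta|^{2\beta-2}\im(\bar\zeta\,d\zeta)\le\Big(\oint\beta|\zeta|^{\beta-1}|d\zeta|\Big)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $\lambda(\zeta):=\beta|\zeta|^{\beta-1}$. Then $\log\lambda$ is subharmonic, and the $1$-form on the left of \eqref{eq:curve} has exterior derivative $\lambda^2\,dx$. By Stokes' theorem and Theorem~\ref{thm:carleman}, \eqref{eq:curve} holds for simple closed polygons of either orientation.

After adding its crossing points as vertices, any closed polygon splits into finitely many simple closed polygons and segments that are traversed back and forth. Both integrals are additive under this splitting, and $\sum L_i^2\le(\sum L_i)^2$ for $L_i\ge0$. So \eqref{eq:curve} holds for all closed polygons. The general case follows by inscribing polygons in $\zeta$.
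\end{proof}

\subsection{Optimal transport}
\begin{theorem}[\cite{Br,Mc}]\label{thm:brenier}
Let $D\subset\R^d$ be a bounded domain and $r:=r(D)$. There are convex Lipschitz functions $V$ on $\R^d$ and $V^*$ on $B_r$ with the following properties. The map $\nabla V$ pushes Lebesgue measure on $D$ forward to Lebesgue measure on $B_r$. We have $|\nabla V|\le r$ a.e.\ in $\R^d$ and $\nabla V^*(\nabla V(x))=x$ a.e.\ in $D$. The Aleksandrov Hessians of $V$ and $V^*$ have determinant $1$ a.e.\ in $D$ and in $B_r$, respectively.
\end{theorem}

The distributional Laplacian of a convex function is a nonnegative measure, and its absolutely continuous part is the trace of the Aleksandrov Hessian. The inequality of arithmetic and geometric means therefore gives, in the sense of measures,
\begin{equation}\label{eq:laplace}
\Delta V\ge d\,\chi_D\quad\text{in }\R^d,\qquad \Delta V^*\ge d\quad\text{in }B_r .
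\end{equation}

\section{Pointwise shape functions subject to the Dirichlet problem}\label{sec:shape}

In this section we formulate the problem and differentiate the cost function along a deformation generated by the adjoint state.

\subsection{Problem formulation and setting}
Let $\Psi:\R^d\to[0,\infty)$ be continuous, subharmonic, radial and radially nondecreasing. We write $\Psi_1$ for its value on the unit sphere.

\begin{definition}
Let $\Omega\subset\R^d$ be a domain of finite measure and $y\in\Omega$. The \emph{state} $u$ is the least harmonic majorant in $\Omega$ of $x\mapsto\Psi((x-y)/r(\Omega))$. The pointwise and the maximum shape function are
\[
j(\Omega,y):=u(y),\qquad J_\infty(\Omega):=\sup_{y\in\Omega}j(\Omega,y).
\]
\end{definition}

Both are invariant under translations and dilations. If $\Omega$ is smooth, then $u$ solves a Dirichlet problem and $j(\Omega,y)$ is the mean of $\Psi((\cdot-y)/r(\Omega))$ with respect to harmonic measure at $y$. We say that $\Omega$ is \emph{essentially a ball centred at $y$} if it is such a ball with a relatively closed polar set removed. In that case $u\equiv\Psi_1$.

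Our main results are the following.

\begin{theorem}\label{thm:exp}
Let $d=2$ and $\Psi(x)=e^{|x|^2}$. For every domain $\Omega$ of finite area and every $y\in\Omega$,
\[
j(\Omega,y)\le e .
\]
Equality holds if and only if $\Omega$ is essentially a disc centred at $y$.
\end{theorem}

\begin{theorem}\label{thm:power}
Let $d\ge2$ and $\Psi(x)=|x|^p$ with $0<p\le d+2$. For every domain $\Omega\subset\R^d$ of finite measure and every $y\in\Omega$,
\[
j(\Omega,y)\le1 .
\]
Equality holds if and only if $\Omega$ is essentially a ball centred at $y$.
\end{theorem}

From now on we take $y=0$. Since $r(\Omega^k)\le r(\Omega)$ and $\Psi$ is radially nondecreasing, every exhaustion by smooth domains satisfies
\begin{equation}\label{eq:lsc}
j(\Omega,0)\le\liminf_{k\to\infty}j(\Omega^k,0).
\end{equation}
In the rest of this section $\Omega$ is smooth and $\Psi\in C^3(\R^d)$.

\subsection{Analysis of the adjoint state equation}
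The adjoint equation for the cost $u\mapsto u(0)$ is
\[
-\Delta G=\delta_0\quad\text{in }\Omega,\qquad G=0\quad\text{on }\partial\Omega,
\]
so the adjoint state is the Green function. By Green's formula, every $v\in C^2(\overline\Omega)$ satisfies
\begin{equation}\label{eq:lagrange}
v(0)+\int_\Omega G\,\Delta v\,dx=\int_{\partial\Omega}v\,|\nabla G|\,ds .
\end{equation}
The left hand side is the Lagrangian of our problem, evaluated at the adjoint state. It depends only on the boundary values of $v$. We may therefore replace the unknown state by the explicit function $\Psi(\cdot/r(\Omega))$.

Let $T:=\infty$ if $d=2$ and $T:=1/(d(d-2)\omega_d)$ if $d\ge3$. Put $\phi:=|x|^{d-2}G$, with $\phi(0):=T$. For $0\le t<T$ we define
\[
\Omega_t:=\{x\in\Omega:\ \phi(x)>t\},\qquad G^t:=G-t|x|^{2-d},\qquad m(t):=1-d(d-2)\omega_d\,t,
\]
and $r(t):=r(\Omega_t)$. Thus $\Omega_0=\Omega$ and $0<m\le1$. In the plane $\phi=G$ and $m\equiv1$. We call $t$ \emph{regular} if $\nabla\phi\ne0$ on $\{x\in\overline\Omega:\phi(x)=t\}$.

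\begin{lemma}\label{lem:level}
\begin{itemize}
\item[(i)] If $t$ is regular, then $\Omega_t$ is a smooth domain with Green function $G^t/m(t)$, and $|\nabla G^t|=|x|^{2-d}|\nabla\phi|$ on $\partial\Omega_t$.
\item[(ii)] Almost every $t$ is regular, and so is every $t$ near $0$ or near $T$. The function $t\mapsto|\Omega_t|$ is locally absolutely continuous on $[0,T)$. Near regular values it is $C^1$, with
\[
\frac{d}{dt}|\Omega_t|=-\int_{\partial\Omega_t}\frac{ds}{|\nabla\phi|}.
\]
\item[(iii)] For every $\eps>0$ we have $B_{(1-\eps)r(t)}\subset\Omega_t\subset B_{(1+\eps)r(t)}$ when $t$ is near $T$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $-\Delta G^t=m(t)\delta_0$ in $\Omega_t$ and $G^t=0$ on $\partial\Omega_t$. On a component of $\Omega_t$ that does not contain $0$, the function $G^t$ would be positive and harmonic with zero boundary values. This is impossible, so $\Omega_t$ is connected and (i) follows.

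Writing $G=E-R$, we get
\begin{equation}\label{eq:phi}
\phi=-\frac1{2\pi}\log|x|-R\quad(d=2),\qquad \phi=T-|x|^{d-2}R\quad(d\ge3).
\end{equation}
Here $R$ is smooth on $\overline\Omega$, and positive there if $d\ge3$. So $\Omega_t$ shrinks to $0$ as $t\to T$, and (iii) follows from the continuity of $R$ at $0$. Formula \eqref{eq:phi} also gives $x\cdot\nabla\phi<0$ near $0$, and Hopf's lemma gives $\nabla\phi\ne0$ on $\partial\Omega$.

Finally, $\phi$ is real analytic and nonconstant on the connected set $\Omega\setminus\{0\}$. Hence its critical set and its level sets have measure zero. The remaining claims of (ii) follow from Sard's theorem and the coarea formula.
\end{proof}

\subsection{Derivative of $j(\cdot)$ via the adjoint state}
For $0\le t<T$ and $\rho>0$ we set
\begin{equation}\label{eq:N}
N(t,\rho):=m(t)\Psi(0)+\int_\Omega(G^t)_+\,\Delta\big[\Psi(x/\rho)\big]\,dx,\qquad M(t):=N(t,r(t)).
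\end{equation}
Up to the factor $m(t)$, this is the Lagrangian of $\Omega_t$ at the perturbed adjoint state. By \eqref{eq:lagrange} and Lemma~\ref{lem:level}(i), for regular $t$,
\begin{equation}\label{eq:Nbdry}
N(t,\rho)=\int_{\partial\Omega_t}\Psi(x/\rho)\,|x|^{2-d}|\nabla\phi|\,ds,\qquad M(t)=m(t)\,j(\Omega_t,0).
\end{equation}
We measure the distance from the conjectured optimum by
\[
\Theta(t):=m(t)\Psi_1-M(t),\qquad\text{so that}\quad \Theta(0)=\Psi_1-j(\Omega,0).
\]

\begin{proposition}\label{prop:derivative}
The function $M$ is locally absolutely continuous on $[0,T)$, and $\Theta(t)\to0$ as $t\to T$. For regular $t$, with $r=r(t)$,
\begin{equation}\label{eq:dM}
\begin{split}
M'(t)={}&\frac1{d\omega_dr^d}\int_{\partial\Omega_t}\frac{ds}{|\nabla\phi|}\ \int_{\partial\Omega_t}\frac xr\cdot(\nabla\Psi)\Big(\frac xr\Big)\,|x|^{2-d}|\nabla\phi|\,ds\\
&-\frac1{r^2}\int_{\Omega_t}|x|^{2-d}(\Delta\Psi)\Big(\frac xr\Big)\,dx+m'(t)\Psi(0).
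\end{split}
\end{equation}
\end{proposition}
\begin{proof}
The level sets of $\phi$ are null sets. So dominated convergence in \eqref{eq:N} shows that $N$ is $C^1$, and that $\partial_tN(t,r)$ equals the second line of \eqref{eq:dM}. By Lemma~\ref{lem:level}(ii), $M$ is locally absolutely continuous and
\[
\frac{r'}{r}=-\frac1{d\omega_dr^d}\int_{\partial\Omega_t}\frac{ds}{|\nabla\phi|}.
\]
Computing $\partial_\rho N$ from \eqref{eq:Nbdry}, we see that $r'\,\partial_\rho N(t,r)$ is the first line of \eqref{eq:dM}. By Lemma~\ref{lem:level}(iii), $j(\Omega_t,0)\to\Psi_1$ as $t\to T$. Since $0<m\le1$, this gives $\Theta(t)\to0$.
\end{proof}

\section{Weighted isoperimetric inequalities}\label{sec:iso}

The Cauchy--Schwarz inequality will remove $|\nabla\phi|$ from \eqref{eq:dM}. This section provides the geometric inequalities that control what is left.

\subsection{The exponential weight}
\begin{theorem}\label{thm:isoexp}
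Let $D\subset\C$ be a smooth domain with $|D|\ge\pi$. Then
\begin{equation}\label{eq:isoexp}
4\pi\int_D(1+|x|^2)e^{|x|^2}\,dx\le\Big(\int_{\partial D}|x|\,e^{|x|^2/2}\,ds\Big)^2 .
\end{equation}
The inequality is strict if $D$ is not simply connected.
\end{theorem}
\begin{proof}
Filling in the holes of $D$ increases the area, strictly increases the left hand side, and decreases the right hand side. We may therefore assume that $\partial D$ is a single positively oriented curve $z:[0,\ell]\to\C$. Put $\beta:=|D|/\pi\ge1$ and
\[
w(s):=\frac12|z(0)|^2+\int_0^s\overline{z(\sigma)}\,z'(\sigma)\,d\sigma,\qquad \zeta(s):=e^{w(s)/\beta}.
\]
Then $\re w=|z|^2/2$ and $w(\ell)-w(0)=2i|D|=2\pi i\beta$. Hence $\zeta$ is a \emph{closed} curve in $\C\setminus\{0\}$. It satisfies
\[
|\zeta|^\beta=e^{|z|^2/2},\qquad \beta\,\zeta'/\zeta=\bar zz'.
\]
Consequently
\[
\oint\beta|\zeta|^{\beta-1}|d\zeta|=\int_{\partial D}|x|\,e^{|x|^2/2}\,ds ,
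\]
and by the divergence theorem
\[
\begin{split}
\oint\frac\beta2|\zeta|^{2\beta-2}\im(\bar\zeta\,d\zeta)&=\frac12\int_0^\ell e^{|z|^2}\im(\bar zz')\,ds\\
&=\frac12\int_D\divv\big(xe^{|x|^2}\big)\,dx=\int_D(1+|x|^2)e^{|x|^2}\,dx .
\end{split}
\]
So \eqref{eq:isoexp} is Lemma~\ref{lem:curve} for the curve $\zeta$.
\end{proof}

\subsection{The quadratic weight}
\begin{theorem}\label{thm:isoquad}
Let $D\subset\R^d$ be a smooth domain and $r:=r(D)$. Then
\begin{equation}\label{eq:isoquad}
r\int_{\partial D}|x|^2\,ds\ge d\int_D|x|^2\,dx+\frac{2d}{d+2}\,r^2|D| .
\end{equation}
\end{theorem}
\begin{proof}
Let $V$ and $V^*$ be as in Theorem~\ref{thm:brenier}, and let $V_\eps:=V*\eta_\eps$ be a mollification. Then $|\nabla V_\eps|\le r$, and $\Delta V_\eps\ge d\,\chi_D*\eta_\eps$ by \eqref{eq:laplace}. We apply the divergence theorem to $|x|^2\nabla V_\eps$ and let $\eps\searrow0$. This gives
\begin{equation}\label{eq:gromov}
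r\int_{\partial D}|x|^2\,ds\ge d\int_D|x|^2\,dx+2\int_Dx\cdot\nabla V\,dx .
\end{equation}
The function $\theta(\xi):=(r^2-|\xi|^2)/2$ is positive in $B_r$ and vanishes on $\partial B_r$. We change variables by $\xi=\nabla V(x)$ and test the second inequality in \eqref{eq:laplace} with $(\theta-\eps)_+$. In the limit $\eps\searrow0$ we obtain
\[
\int_Dx\cdot\nabla V\,dx=\int_{B_r}\nabla V^*\cdot\xi\,d\xi=-\int_{B_r}\nabla V^*\cdot\nabla\theta\,d\xi\ge d\int_{B_r}\theta\,d\xi=\frac d{d+2}\,r^2|D| .
\]
Inserting this into \eqref{eq:gromov} yields the claim.
\end{proof}

Every ball, whatever its centre, gives equality in \eqref{eq:isoquad}. This is what allows us to reach the end point $p=d+2$.

\section{Characterisation of the maximisers of $J_\infty(\cdot)$}\label{sec:max}

We first treat smooth domains and then remove the smoothness assumption.

\subsection{Monotonicity for smooth domains}
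\begin{proposition}\label{prop:exp}
Let $d=2$ and $\Psi(x)=e^{|x|^2}$, and let $\Omega$ be smooth. Then $\Theta$ is nonincreasing and nonnegative. If $\Theta(0)=0$, then $G$ is radial near $0$.
\end{proposition}
\begin{proof}
We have $x\cdot\nabla\Psi=2|x|^2\Psi$ and $\Delta\Psi=4(1+|x|^2)\Psi$. Let $t$ be regular, $r=r(t)$ and $D:=\Omega_t/r$, so that $|D|=\pi$. By \eqref{eq:dM} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dMexp}
\begin{split}
M'(t)&=\frac1{\pi r^4}\int_{\partial\Omega_t}\frac{ds}{|\nabla G|}\int_{\partial\Omega_t}|x|^2e^{|x|^2/r^2}|\nabla G|\,ds-4\int_D(1+|x|^2)e^{|x|^2}\,dx\\
&\ge\frac1\pi\Big(\int_{\partial D}|x|\,e^{|x|^2/2}\,ds\Big)^2-4\int_D(1+|x|^2)e^{|x|^2}\,dx .
\end{split}
\end{equation}
The last expression is nonnegative by Theorem~\ref{thm:isoexp}. So $\Theta=e-M$ is nonincreasing, and it tends to zero by Proposition~\ref{prop:derivative}.

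Now assume $\Theta(0)=0$. Then $M$ is constant, so the Cauchy--Schwarz inequality in \eqref{eq:dMexp} is an equality for all large $t$. This means that
\begin{equation}\label{eq:CS}
|x|\,e^{|x|^2/(2r(t)^2)}\,|\nabla G|\quad\text{is constant on }\partial\Omega_t .
\end{equation}
Near $0$ we can write $G=-\frac1{2\pi}\log|g|-R(0)$, where $g$ is holomorphic with $g(0)=0$ and $g'(0)=1$. Let $f(w)=\sum_{n\ge1}a_nw^n$, $a_1=1$, be the local inverse of $g$. For large $t$ the set $\Omega_t$ is the image under $f$ of a small disc $\{|w|<\rho\}$, and
\[
r(t)^2=S(\rho):=\sum_{n\ge1}n|a_n|^2\rho^{2n},\qquad |\nabla G(f(w))|=\frac1{2\pi|wf'(w)|}.
\]
Write $\log(wf'/f)=\sum_{k\ge1}c_kw^k$. Then \eqref{eq:CS} says that
\[
\re\sum_{k\ge1}c_kw^k-\frac{|f(w)|^2}{2S(\rho)}
\]
is constant on $|w|=\rho$. The vanishing of its $k$-th Fourier coefficient reads $c_kS(\rho)=\sum_na_{n+k}\bar a_n\rho^{2n}$. Since this holds for all small $\rho$,
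\[
a_{n+k}\,\bar a_n=n\,c_k\,|a_n|^2\qquad\text{for all }n,k\ge1 .
\]
Suppose $c_k\ne0$ for some $k$. By induction $a_{1+lk}=c_k^l\prod_{i=0}^{l-1}(1+ik)$, so $|a_{1+lk}|\ge l!\,|c_k|^l$ for all $l$. This contradicts the convergence of the series for $f$. Hence all $c_k$ vanish, $f(w)=w$, and $G$ is radial near $0$.
\end{proof}

For the power $d+2$ we use the normalised moment of inertia
\[
\iota(t):=\frac{d+2}{d\omega_d\,r(t)^{d+2}}\int_{\Omega_t}|x|^2\,dx .
\]
Clearly $\iota(t)\ge1$. For regular $t$, equality holds only if $\Omega_t$ is a ball centred at $0$.

\begin{proposition}\label{prop:power}
Let $\Psi(x)=|x|^{d+2}$ and let $\Omega\subset\R^d$ be smooth. Then for regular $t$,
\begin{equation}\label{eq:dTheta}
\Theta'(t)\le-\frac{d^3\omega_d}{d+2}\,(\iota(t)-1)^2 .
\end{equation}
In particular $\Theta$ is nonincreasing and nonnegative. If $\Theta(0)=0$, then $G$ is radial near $0$.
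\end{proposition}
\begin{proof}
We have $x\cdot\nabla\Psi=(d+2)\Psi$, $\Delta\Psi=2d(d+2)|x|^d$ and $\Psi(0)=0$. Put
\[
b:=\frac1{d\omega_dr^{d+1}}\int_{\partial\Omega_t}|x|^2\,ds .
\]
By \eqref{eq:dM} and the Cauchy--Schwarz inequality,
\[
\begin{split}
M'(t)&=\frac{d+2}{d\omega_dr^{2d+2}}\int_{\partial\Omega_t}\frac{ds}{|\nabla\phi|}\int_{\partial\Omega_t}|x|^4|\nabla\phi|\,ds-\frac{2d(d+2)}{r^{d+2}}\int_{\Omega_t}|x|^2\,dx\\
&\ge d\omega_d\big((d+2)b^2-2d\,\iota\big).
\end{split}
\]
Theorem~\ref{thm:isoquad} states that $b\ge(d\iota+2)/(d+2)$. Therefore
\[
(d+2)b^2-2d\,\iota\ge\frac{(d\iota+2)^2}{d+2}-2d\,\iota=2-d+\frac{d^2}{d+2}(\iota-1)^2 .
\]
Since $\Theta'=d\omega_d(2-d)-M'$, we obtain \eqref{eq:dTheta}. Nonnegativity follows from $\Theta(t)\to0$. If $\Theta(0)=0$, then $\iota(t)=1$ for some regular $t$. Then $\Omega_t$ is a ball centred at $0$, and $G^t$ is radial in it by Lemma~\ref{lem:level}(i).
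\end{proof}

\subsection{Global maximisers}
\begin{proof}[Proof of Theorems~\ref{thm:exp} and \ref{thm:power}]
Let first $\Psi(x)=e^{|x|^2}$ with $d=2$, or $\Psi(x)=|x|^{d+2}$. For smooth domains, Propositions~\ref{prop:exp} and \ref{prop:power} give $\Theta(0)\ge0$, that is, $j(\Omega,0)\le\Psi_1$. By \eqref{eq:lsc} the same bound holds for all domains of finite measure.

Assume now that $j(\Omega,0)=\Psi_1$. Let $G=E-R$ be the Green function of $\Omega$, and define $\phi$, $G^t$ and $\Omega_t$ as before. Let $G_k$, $\Omega^k_t$ and $\Theta_k$ be the corresponding objects for an exhaustion $\Omega^k$. By \eqref{eq:phi} there is $\delta>0$ such that $\overline{B_\delta}\subset\Omega^1$ and $x\cdot\nabla\phi<0$ in $\overline{B_\delta}\setminus\{0\}$. Fix $t$ with $\max_{\partial B_\delta}\phi<t<T$.

The maximum principle for $G_k-t|x|^{2-d}$ in $\Omega^k\setminus\overline{B_\delta}$ shows that $\Omega^k_t\subset B_\delta$. As $G_k$ increases to $G$, the sets $\Omega^k_t$ increase to $\Omega_t$. So $\Omega_t$ is a smooth domain contained in $B_\delta$, with Green function $G^t/m(t)$. Dominated convergence in \eqref{eq:N}, the monotonicity of $\Theta_k$ and \eqref{eq:lsc} give
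\[
0\le m(t)\big(\Psi_1-j(\Omega_t,0)\big)=\lim_{k\to\infty}\Theta_k(t)\le\limsup_{k\to\infty}\Theta_k(0)\le\Psi_1-j(\Omega,0)=0 .
\]
Thus equality holds for the smooth domain $\Omega_t$. By the two propositions, $G^t$ is radial near $0$. Then the harmonic function $R$ is constant near $0$, and hence in all of $\Omega$.

It follows that $\Omega$ lies in the ball $B:=\{E>R(0)\}$ and that $G$ is the restriction of the Green function of $B$. Since $G$ does not tend to zero at any point of $B\cap\partial\Omega$, this set is polar. It does not disconnect $B$, so $\Omega=B\setminus\partial\Omega$ is essentially a ball centred at $0$. The converse was noted in Section~\ref{sec:shape}.

Finally, let $\Psi(x)=|x|^p$ with $0<p<d+2$, and let $u$ be the state for the exponent $d+2$. Then $u^{p/(d+2)}$ is a superharmonic majorant of $|x/r(\Omega)|^p$. Hence $j(\Omega,0)\le u(0)^{p/(d+2)}\le1$, and equality forces $u(0)=1$.
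\end{proof}

\subsection{Local maximisers}
We call a smooth domain $\Omega$ a \emph{local maximiser} of $J_\infty$ if for every $X\in C_c^\infty(\R^d,\R^d)$ with flow $\Phi_t$ we have $J_\infty(\Phi_t(\Omega))\le J_\infty(\Omega)$ for all small $t>0$. The next result uses only the elementary half of the Danskin formula of \cite{St}: a direction that increases the cost at one active point also increases the maximum.

\begin{corollary}
Let $d=2$ and $\Psi(x)=e^{|x|^2}$. Every smooth local maximiser of $J_\infty$ is a disc.
\end{corollary}
\begin{proof}
The function $j(\Omega,\cdot)$ is continuous, exceeds $1$ in $\Omega$, and tends to $1$ at $\partial\Omega$. So it attains its maximum, say at $0$. Choose $X$ equal to $\nabla G/|\nabla G|^2$ in $\overline\Omega$ near $\partial\Omega$. Then $\Phi_t(\Omega)=\Omega_t$ for small $t$, and
\[
M(0)=J_\infty(\Omega)\ge J_\infty(\Omega_t)\ge j(\Omega_t,0)=M(t)\ge M(0).
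\]
So $M$ is constant near $t=0$. By \eqref{eq:dMexp} and the strict case of Theorem~\ref{thm:isoexp}, $\Omega$ is simply connected. Let $f=\sum_{n\ge1}a_nz^n$ map $\D$ conformally onto $\Omega$. With $\rho=e^{-2\pi t}$,
\[
M(t)=\frac1{2\pi}\int_0^{2\pi}\exp\bigg(\frac{|f(\rho e^{i\theta})|^2}{\sum_nn|a_n|^2\rho^{2n}}\bigg)\,d\theta .
\]
This is real analytic in $t>0$, so $M\equiv e$. Theorem~\ref{thm:exp} shows that $\Omega$ is a disc.
\end{proof}

\section{Holomorphic functions and examples}\label{sec:holo}

In this section $\langle F\rangle$ denotes the mean of a function $F$ over the unit circle. For $f$ holomorphic in $\D$ we put $f_\rho(e^{i\theta}):=f(\rho e^{i\theta})$.

\subsection{The sharp Chang--Marshall inequality}
\begin{theorem}\label{thm:holo}
Let $f(z)=\sum_{n\ge1}a_nz^n$ be holomorphic and nonconstant in $\D$.
\begin{itemize}
\item[(a)] Suppose that the set $f(\D)$ has finite area $A$. Then $f\in H^2$, and its boundary values satisfy
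\[
\big\langle e^{\pi|f|^2/A}\big\rangle\le e,\qquad \big\langle|f|^4\big\rangle\le(A/\pi)^2 .
\]
In either inequality, equality holds if and only if $|f|^2=A/\pi$ a.e.\ on the circle.
\item[(b)] Suppose that $\sum n|a_n|^2\le1$, and let $0<\alpha\le1$. Then
\[
\big\langle e^{\alpha|f|^2}\big\rangle\le e^\alpha ,
\]
with equality if and only if $f(z)=cz$ with $|c|=1$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Let $\Omega:=f(\D)$ and let $u$ be the state for $\Psi(x)=e^{|x|^2}$ and $y=0$. Then $u\circ f$ is harmonic and majorises $e^{\pi|f|^2/A}$. By Theorem~\ref{thm:exp},
\[
\big\langle e^{\pi|f_\rho|^2/A}\big\rangle\le u(0)\le e\qquad\text{for all }\rho<1 .
\]
So $f\in H^2$, and Fatou's lemma gives the first inequality. If equality holds, then $u(0)=e$, so $|f|^2\le A/\pi$ by Theorem~\ref{thm:exp}. This forces $|f|^2=A/\pi$ a.e.\ on the circle. The converse is clear. The second inequality follows in the same way from Theorem~\ref{thm:power} with $d=2$ and $p=4$.

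(b) We have $A\le\pi\sum n|a_n|^2\le\pi$. Jensen's inequality and (a) give
\[
\big\langle e^{\alpha|f|^2}\big\rangle\le\big\langle e^{\pi|f|^2/A}\big\rangle^\alpha\le e^\alpha .
\]
In the case of equality, $|f|^2=A/\pi=1$ a.e.\ on the circle. Then $\sum|a_n|^2=1\ge\sum n|a_n|^2$, so $a_n=0$ for $n\ge2$. The converse is again clear.
\end{proof}

\subsection{A direct argument for the Dirichlet integral}
Under the original hypothesis of Chang and Marshall, the method reduces to a short computation on circles. It also covers vector valued functions, and it improves the constant when $f$ vanishes to higher order.

\begin{proposition}
Let $f(z)=\sum_{n\ge k}a_nz^n$ be holomorphic in $\D$ with values in $\C^\nu$, where $k\ge1$ and $a_k\ne0$. Put $S(\rho):=\sum n|a_n|^2\rho^{2n}$. Then
\[
\Lambda(\rho):=\big\langle e^{|f_\rho|^2/S(\rho)}\big\rangle
\]
is nonincreasing on $(0,1)$. In particular $\langle e^{|f|^2}\rangle\le e^{1/k}$ whenever $\sum n|a_n|^2\le1$.
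\end{proposition}
\begin{proof}
Fix $\rho$ and multiply $f$ by a constant so that $S(\rho)=1$. Write $F(\theta):=f(\rho e^{i\theta})$ and $q:=\sum_{l=1}^\nu F_l'\,\overline{F_l}$. Then
\[
\re q=\tfrac12(|F|^2)',\qquad \langle q\rangle=iS(\rho)=i,\qquad \rho\,\partial_\rho|f_\rho|^2=2\im q,\qquad \rho S'(\rho)=2\langle|F'|^2\rangle .
\]
Therefore
\[
\tfrac12\rho\,\Lambda'(\rho)=\big\langle e^{|F|^2}\im q\big\rangle-\big\langle|F'|^2\big\rangle\big\langle|F|^2e^{|F|^2}\big\rangle .
\]
The curve $\zeta(\theta):=\exp\big(\frac12|F(0)|^2+\int_0^\theta q\big)$ is closed, because $\int_0^{2\pi}q=2\pi i$. It satisfies $|\zeta|^2=e^{|F|^2}$ and $\zeta'=q\zeta$. Lemma~\ref{lem:curve} with $\beta=1$ is the classical isoperimetric inequality. Together with $|q|\le|F||F'|$ it gives
\[
\big\langle e^{|F|^2}\im q\big\rangle\le\big\langle|q|\,e^{|F|^2/2}\big\rangle^2\le\big\langle|F'|^2\big\rangle\big\langle|F|^2e^{|F|^2}\big\rangle .
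\]
Hence $\Lambda'\le0$. As $\rho\searrow0$ we have $|f_\rho|^2/S(\rho)\to1/k$ uniformly, so $\Lambda\le e^{1/k}$. The last claim follows from $S(\rho)\le1$ and Fatou's lemma.
\end{proof}

\subsection{Sharpness of the exponents}
We close with two known examples.

\begin{example}[cf.\ \cite{Sa}]
Let $\Omega=B_1$, $|y|=c<1$ and $\Psi(x)=|x|^p$. By Poisson's formula, $j(B_1,y)$ equals $1-c^2$ times the mean of $|x-y|^{p-d}$ over the unit sphere. For $p=d+2$ this is exactly $1-c^4$. For general $p$,
\[
j(B_1,y)=1+\Big(\frac{(p-d)(p-2)}{2d}-1\Big)c^2+O(c^4).
\]
The coefficient of $c^2$ is positive when $p>d+2$. So the range of $p$ in Theorem~\ref{thm:power} cannot be enlarged.
\end{example}

\begin{example}[cf.\ \cite{CM}]
For $0<a<1$ put $L:=-\log(1-a^2)$ and $f(z):=-L^{-1/2}\log(1-az)$. Then $\sum n|a_n|^2=1$. For $|\theta|\le1-a$ we have $|1-ae^{i\theta}|\le2e^{-L}$, so $|f(e^{i\theta})|^2\ge L-2\log2$ when $a$ is near $1$. This arc has length at least $e^{-L}$. Hence $\langle e^{\alpha|f|^2}\rangle\to\infty$ as $a\to1$ for every $\alpha>1$. So the exponents in Theorems~\ref{thm:exp} and \ref{thm:holo}(b) cannot be increased, even at the price of a larger constant.
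\end{example}

\end{document}
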